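\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\title[The metric Kwapie\'n problem]{The metric Kwapie\'n problem\\
and Euclidean distortion in nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

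\begin{document}
\begin{abstract}
We construct a metric space that embeds bi-Lipschitzly into $L_p$ for every $p\ne2$, and into an Alexandrov space of nonnegative curvature, but not into Hilbert space. Thus Kwapie\'n's theorem has no metric analogue, even for spaces that embed into both a $2$-uniformly smooth and a $2$-uniformly convex Banach space. In the positive direction, we prove that every $n$-point metric space with Markov type $2$ constant $M$ embeds into Hilbert space with distortion $O(M\sqrt{\log n})$. It follows that the largest Euclidean distortion of $n$ points in an Alexandrov space of nonnegative curvature has order $\sqrt{\log n}$.
\end{abstract}
\maketitle

\section{Introduction}
We study how close to Hilbert space a metric space must be if it satisfies metric versions of type $2$ and cotype $2$.
For Banach spaces the answer is Kwapie\'n's theorem~\cite{Kw}: Rademacher type $2$ and cotype $2$ together characterize Hilbert space up to isomorphism.
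We show that this fails for metric spaces even when type and cotype are replaced by embeddability into all the spaces $L_p$ with $p\ne2$.
We also find the sharp bound on the Euclidean distortion of finite sets that follows from Markov type $2$ alone.

Alexandrov spaces of nonnegative curvature are a natural test for these questions.
Ohta~\cite{Ohta} proved that they have Markov type $2$.
Eskenazis, Mendel, and Naor~\cite{EMN} announced that they have metric cotype $2$ in the sense of~\cite{MN}.
Sun and Zhang~\cite{SZ} proved this and showed that the optimal scaling parameter in dimension $n$ has order $n$, while the Hilbertian, or \emph{sharp}, scale is $\sqrt n$.
These spaces need not embed into Hilbert space~\cite{ANN,KN}.
One may therefore ask how far from Euclidean their subsets can be, and whether the sharp scale, or any stronger form of cotype, would make them Euclidean.

We begin with the relevant notions.
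\begin{definition}
A map $f:(X,d)\to(Y,d_Y)$ has \emph{distortion} at most $C$ if there is $a>0$ such that
\[
a\,d(x,y)\le d_Y(f(x),f(y))\le Ca\,d(x,y)\qquad(x,y\in X).
\]
We say that $X$ \emph{embeds} into $Y$ if there is such a map with $C<\infty$.
For $1\le p<\infty$, the infimal distortion of a map from $X$ to $L_p$ is denoted by $c_p(X)$.
\end{definition}

\begin{definition}[Ball~\cite{Ball}]
The \emph{Markov type $2$ constant} $M_2(X)$ is the infimum of those $M\ge1$ for which
\[
\E\, d(f(Z_t),f(Z_0))^2\le M^2t\,\E\, d(f(Z_1),f(Z_0))^2\qquad(t\in\N)
\]
for every stationary reversible Markov chain $(Z_t)$ on a finite set and every map $f$ from that set to $X$.
\end{definition}

We write CBB$(0)$ for an Alexandrov space of nonnegative curvature. Only two facts about complete CBB$(0)$ spaces will be used.
The first is the inequality of Lang and Schroeder~\cite{LS}: if $Z,Z'$ are independent copies of a finitely supported random point, then
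\begin{equation}\label{eq:ls}
\E\, d(Z,Z')^2\le2\,\E\, d(Z,z)^2\qquad\text{for every point }z.
\end{equation}
The second concerns the Wasserstein space $\mathcal P_2(\R^3)$, which is complete and CBB$(0)$.
Andoni, Naor, and Neiman~\cite[Theorem 1]{ANN} proved that the square root of every finite metric embeds into it with distortion arbitrarily close to $1$.

Any metric notion of type $2$ should hold in $L_q$ for $2<q<\infty$, and any metric notion of cotype $2$ should hold in $L_p$ for $1<p<2$.
A Banach space that embeds linearly into both is isomorphic to a Hilbert space, as already follows from the work of Kadec and Pe{\l}czy\'nski~\cite{KP}.
The closest earlier result for metric spaces is due to Naor and Young~\cite{NY}.
For each $q>2$, they used the Heisenberg group to construct a metric space that embeds into $\ell_1$ and $\ell_q$ but not into Hilbert space.
Their obstruction comes from uniform convexity, so it also excludes embeddings into $L_p$ for $1<p<2$.
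This leaves the following weak form of the metric Kwapie\'n problem.
\begin{question}\label{q:main}
Let $1<p<2<q<\infty$. Must a metric space that embeds into both $L_p$ and $L_q$ embed into Hilbert space?
\end{question}

One space gives a negative answer for all $p$ and $q$.
\begin{theorem}\label{thm:main}
There is a locally finite metric space that embeds into $L_p$ for every $p\in[1,\infty)\setminus\{2\}$, and into $\mathcal P_2(\R^3)$, but does not embed into Hilbert space.
\end{theorem}
This space has Markov type $2$, sharp metric cotype $2$~\cite{MN}, and Markov convexity $2$~\cite{LNP}.
More generally, it has every bi-Lipschitz invariant property that passes to subsets and holds in at least one $L_p$ with $p\ne2$.
No combination of such properties can characterize the subsets of Hilbert space.
The example also shows that Lipschitz maps from $L_q$ to $L_p$ need not factor through a subset of Hilbert space (Corollary~\ref{cor:factor}).

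The second theorem describes what does follow from type $2$.
\begin{theorem}\label{thm:finite}
Every metric space $X$ with $n\ge2$ points satisfies
\[
c_2(X)\lesssim M_2(X)\sqrt{\log n}.
\]
The largest Euclidean distortion of an $n$-point subset of a complete CBB$(0)$ space has order $\sqrt{\log n}$.
\end{theorem}
Here and below, implicit constants are universal and logarithms are natural unless a base is shown.
For arbitrary metric spaces the optimal order is $\log n$~\cite{Bou,LLR}.
Chang, Naor, and Ren~\cite{CNR} obtained the order $\sqrt{\log n}$ for spaces that embed quasisymmetrically into Hilbert space, a class that excludes $\mathcal P_2(\R^3)$~\cite{ANN}.
For subsets of $L_p$ with $p>2$, Naor and Ren~\cite{NR} proved the bound $O(p^3\sqrt{\log n}\log\log n)$.
Markov type was used earlier by Naor~\cite{Naor} to bound average distortion.

For Theorem~\ref{thm:main}, we use Hamming cubes of geometrically increasing dimensions.
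In Hilbert space, the costs of separating their antipodal points add up.
When $p<2$ these costs decay geometrically, and when $p>2$ they combine in an $\ell_p$ sum.
The two resulting metrics are different. The key step is to find one Hilbertian term, of bounded cost, that makes them equivalent.
For Theorem~\ref{thm:finite}, we combine Ball's duality method with an entropy estimate and then sum over scales.

\section{Proof of Theorem~\ref{thm:main}}
We construct finite metric spaces $X_r$, $r\in\N$, such that
\begin{equation}\label{eq:range}
c_p(X_r)\lesssim1+|p-2|^{-1/2}\quad(p\ne2),
\qquad
c_2(X_r)^2\ge\frac38\sum_{s=1}^r\frac1s .
\end{equation}

Fix $r$. Put $N_s=4^s$ and $S=[N_1]\times\cdots\times[N_r]$, where $[N]=\{1,\ldots,N\}$.
We regard $x\in\F_2^S$ as an $r$-dimensional array of bits.
Its $s$-th \emph{marginal} $x_s\in\F_2^{N_s}$ is given by
\[
x_s(a)=\sum_{i\in S:\,i_s=a}x(i)\qquad(a\in[N_s]),
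\]
and $|x_s|$ denotes its Hamming weight.

Let $E_1,\ldots,E_r$ be independent, with $E_s$ uniform among the two-element subsets of $[N_s]$.
A fixed element of $S$ belongs to the random box $E=E_1\times\cdots\times E_r$ with probability
\[
\theta=\prod_{s=1}^r\frac2{N_s}.
\]
Write $x(E)=\sum_{i\in E}x(i)\in\F_2$.

\begin{definition}\label{def:X}
For $x\in\F_2^S$, set
\[
H(x)=\frac{\Prob(x(E)=1)}{\theta},
\qquad
D(x)=H(x)+\max_{1\le s\le r}\frac{|x_s|}{s}.
\]
Let $X_r$ be the quotient of $\F_2^S$ by the subgroup $\{x:D(x)=0\}$, with the metric
\[
d(u,v)=\sqrt{D(u+v)}.
\]
\end{definition}
The subgroup $\{D=0\}$ is the common kernel of the linear maps $x\mapsto x_s$ and $x\mapsto x(E)$.
Hence these maps, as well as $H$ and $D$, are defined on $X_r$.
Since $D$ is subadditive, both $d$ and $d^2$ are metrics.
The term $H$ is Hilbertian: the map $h(u)=\theta^{-1/2}\mathbf 1_{\{u(E)=1\}}\in L_2(\Prob)$ satisfies
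\begin{equation}\label{eq:h}
\|h(u)-h(v)\|^2=H(u+v).
\end{equation}

\subsection{The upper bound for \texorpdfstring{$c_p(X_r)$}{cp(Xr)}}
An array with a single nonzero entry has $H=1$. Nevertheless, $H$ controls all the marginals at once, up to complementation, with no loss in $r$.
\begin{lemma}\label{lem:box}
For every $x\in\F_2^S$ and $1\le s\le r$,
\[
\min\{|x_s|,\,N_s-|x_s|\}\le2H(x).
\]
\end{lemma}
\begin{proof}
To \emph{contract} an array in direction $t$ is to add its two slices indexed by $E_t$.
Contracting $x$ in all directions, in any order, gives $x(E)$.
A contracted array has odd weight exactly when the $t$-th marginal of the array before contraction takes different values at the two points of $E_t$.
If this marginal has weight $k$, the probability of that event is
\begin{equation}\label{eq:pair}
\frac{2k(N_t-k)}{N_t(N_t-1)}.
\end{equation}

We contract first in direction $s$. By~\eqref{eq:pair}, the result has odd weight with probability at least $\min\{|x_s|,N_s-|x_s|\}/N_s$.
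Suppose now that the current array has odd weight, and let $t$ be the next direction.
The $t$-th marginal then has odd weight $k$.
As $N_t$ is even, $1\le k\le N_t-1$, and~\eqref{eq:pair} is at least $2/N_t$.
The sets $E_t$ are independent, so
\[
\Prob(x(E)=1)\ge\frac{\min\{|x_s|,N_s-|x_s|\}}{N_s}\prod_{t\ne s}\frac2{N_t}
=\frac\theta2\min\{|x_s|,N_s-|x_s|\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
For $p\in[1,\infty)\setminus\{2\}$, we have $c_p(X_r)\lesssim1+|p-2|^{-1/2}$.
\end{lemma}
\begin{proof}
Since Hilbert space is isometric to a subspace of $L_p$, so is every finite $\ell_p$ sum of Euclidean spaces. It suffices to embed $X_r$ into such a sum.
In the formulas for the embeddings, we view $u_s$ as a real vector with entries in $\{0,1\}$.
Fix $u,v\in X_r$, and write $x=u+v$, $H=H(x)$, and $D=D(x)$.

\textbf{Step 1. Heavy and light marginals.}
Call $s$ \emph{heavy} if $|x_s|>N_s/2$, and \emph{light} otherwise.
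Let $U$ be the maximum of $N_s/s$ over heavy $s$, with $U=0$ if there are none.
Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:light}
|x_s|\le2H\qquad\text{for every light }s.
\end{equation}
Consequently,
\begin{equation}\label{eq:DU}
H\le D,\qquad U\le2D,\qquad D\le3H+U.
\end{equation}
The sequence $N_s/s$ at least doubles at each step. Therefore, for every $p\ge1$,
\begin{equation}\label{eq:heavy}
\sum_{s\text{ heavy}}\Big(\frac{N_s}s\Big)^{p/2}\le\frac{U^{p/2}}{1-2^{-p/2}}\le4U^{p/2}.
\end{equation}

\textbf{Step 2. The case $p>2$.}
Define
\[
f(u)=\big(h(u),(s^{-1/2}u_s)_{s=1}^r\big)
\in L_2(\Prob)\oplus_p\ell_2^{N_1}\oplus_p\cdots\oplus_p\ell_2^{N_r}.
\]
By~\eqref{eq:h},
\[
\|f(u)-f(v)\|^p=H^{p/2}+\sum_{s=1}^r\Big(\frac{|x_s|}s\Big)^{p/2}.
\]
One of these terms is at least $(D/2)^{p/2}$.
By~\eqref{eq:light}--\eqref{eq:heavy}, their sum is at most
\[
H^{p/2}+4U^{p/2}+(2H)^{p/2}\sum_{s=1}^\infty s^{-p/2}
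\le(2D)^{p/2}\Big(6+\frac2{p-2}\Big).
\]
Thus the distortion is at most $2(6+2/(p-2))^{1/2}$.

\textbf{Step 3. The case $1\le p<2$.}
Define instead
\[
f(u)=\big(h(u),(s^{-1/2}N_s^{1/2-1/p}u_s)_{s=1}^r\big)
\in L_2(\Prob)\oplus_p\ell_p^{N_1}\oplus_p\cdots\oplus_p\ell_p^{N_r},
\]
so that
\[
\|f(u)-f(v)\|^p=H^{p/2}+\sum_{s=1}^r\Big(\frac{N_s}s\Big)^{p/2}\frac{|x_s|}{N_s}.
\]
Keeping only the first term and the largest heavy index, we get
\[
\|f(u)-f(v)\|^p\ge H^{p/2}+\tfrac12U^{p/2}\ge\tfrac12(H+U)^{p/2}\ge\tfrac12(D/3)^{p/2}.
\]
By~\eqref{eq:light}, the light indices contribute at most
\[
\sum_{s:\,N_s\le2H}N_s^{p/2}+2H\sum_{s:\,N_s>2H}N_s^{p/2-1}
\le(2H)^{p/2}\Big(2+\frac1{1-2^{p-2}}\Big).
\]
Using~\eqref{eq:DU}, \eqref{eq:heavy}, and $1-2^{p-2}\ge(2-p)/2$, we obtain
\[
\|f(u)-f(v)\|^p\le(2D)^{p/2}\Big(7+\frac2{2-p}\Big).
\]
The distortion is therefore $\lesssim(2-p)^{-1/p}\lesssim(2-p)^{-1/2}$.
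\end{proof}

\subsection{The lower bound for \texorpdfstring{$c_2(X_r)$}{c2(Xr)}}
As in the work of Khot and Naor~\cite{KN} on quotients of the Hamming cube, we derive a Poincar\'e inequality by examining characters.

For $i\in S$, let $g_i\in X_r$ be the class of the array $\mathbf 1_{\{i\}}$. Then $H(g_i)=1$ and $D(g_i)=2$.
An \emph{$s$-line} is a subset of $S$ obtained by fixing all coordinates except the $s$-th.
The $s$-lines partition $S$ into sets of size $N_s$.
Let $x$ be the indicator of one of them.
Every box meets the line in zero or two points, so $x(E)=0$ always.
The marginal $x_s$ is the all-ones vector, and the other marginals vanish because $N_s$ is even.
Hence all $s$-lines define the same element $z_s\in X_r$, and
\begin{equation}\label{eq:line}
z_s=\sum_{i\in\ell}g_i\quad\text{for every $s$-line }\ell,
\qquad
D(z_s)=\frac{N_s}s.
\end{equation}

\begin{lemma}\label{lem:lower}
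Every map $f$ from $X_r$ to a Hilbert space satisfies
\begin{equation}\label{eq:poincare}
\sum_{s=1}^r\frac1{N_s}\E_u\|f(u+z_s)-f(u)\|^2
\le\frac43\,\E_{u,i}\|f(u+g_i)-f(u)\|^2,
\end{equation}
where $u\in X_r$ and $i\in S$ are independent and uniform.
In particular, $c_2(X_r)^2\ge\frac38\sum_{s=1}^r1/s$.
\end{lemma}
\begin{proof}
For a character $\chi:X_r\to\{-1,1\}$, let $\delta(\chi)$ be the proportion of $i\in S$ with $\chi(g_i)=-1$.
If $\chi(z_s)=-1$, then by~\eqref{eq:line} every $s$-line contains such an $i$. Thus $1/N_s\le\delta(\chi)$.
Summing a geometric series, we find that
\[
\sum_{s:\,\chi(z_s)=-1}\frac1{N_s}\le\frac43\,\delta(\chi).
\]
Multiply this by $4\|\widehat f(\chi)\|^2$ and sum over $\chi$. The result is~\eqref{eq:poincare}, because Parseval's identity gives
\[
\E_u\|f(u+z)-f(u)\|^2=4\sum_{\chi:\,\chi(z)=-1}\|\widehat f(\chi)\|^2\qquad(z\in X_r).
\]
Finally, suppose that $d(u,v)\le\|f(u)-f(v)\|\le Cd(u,v)$ for all $u,v$.
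The left side of~\eqref{eq:poincare} is then at least $\sum_{s\le r}1/s$, and the right side is at most $\frac83C^2$.
\end{proof}

Together, Lemmas~\ref{lem:upper} and~\ref{lem:lower} establish~\eqref{eq:range}.

\subsection{The main theorem}
It remains to place the spaces $X_r$ far apart.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $d^2$ is a metric on $X_r$, the theorem of~\cite{ANN} and a dilation of $\R^3$ give maps $\mu_r:X_r\to\mathcal P_2(\R^3)$ with
\[
d(u,v)\le W_2(\mu_r(u),\mu_r(v))\le2d(u,v).
\]
Choose numbers $R_r\ge\operatorname{diam}X_r$ such that $R_{r+1}\ge4R_r$ and $W_2(\mu_r(u),\delta_0)\le R_r$ for all $u\in X_r$.
Let $X$ be the disjoint union of the $X_r$, with distance $R_r$ between points of $X_r$ and $X_{r'}$ whenever $r'<r$.
This is a locally finite metric space. By Lemma~\ref{lem:lower}, it does not embed into Hilbert space.

Fix $p\ne2$. Lemma~\ref{lem:upper} gives $C<\infty$ and maps $f_r:X_r\to L_p$ with $f_r(0)=0$ and
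$d(u,v)\le\|f_r(u)-f_r(v)\|\le Cd(u,v)$.
Choose a unit vector $e$ and put $f(u)=f_r(u)+4CR_re$ for $u\in X_r$.
Since $\|f_r(u)\|\le CR_r$, for $u\in X_r$, $v\in X_{r'}$, and $r'<r$ we have
\[
CR_r\le\|f(u)-f(v)\|\le6CR_r.
\]
Hence $X$ embeds into $L_p$.
The same estimate, with $C=2$, applies to the measures $\mu_r(u)$ translated by $(8R_r,0,0)$. Thus $X$ embeds into $\mathcal P_2(\R^3)$.
\end{proof}

For the target $\ell_1$, the next statement was proved in~\cite{NY}.
\begin{corollary}\label{cor:factor}
For $1<p<2<q<\infty$, there is a Lipschitz map $T:L_q\to L_p$ that cannot be written as $T=\beta\circ\alpha$ with $\alpha:L_q\to\ell_2$ and $\beta:\alpha(L_q)\to L_p$ Lipschitz.
\end{corollary}
\begin{proof}
Let $f:X\to L_q$ and $g:X\to L_p$ be the embeddings from Theorem~\ref{thm:main}.
By the theorem of Naor, Peres, Schramm, and Sheffield~\cite{NPSS}, every Lipschitz map from a subset of $L_q$ to $L_p$ has a Lipschitz extension to $L_q$.
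Let $T$ extend $g\circ f^{-1}$. If $T=\beta\circ\alpha$, then $\alpha\circ f$ embeds $X$ into $\ell_2$, which is impossible.
\end{proof}

We close the section with two comments on the example.
\begin{remark}
Every snowflake of $X$ is Euclidean.
Indeed, for $1\le p<2$, Schoenberg's theorem says that $L_p$ with the metric $\|u-v\|^{p/2}$ is isometric to a subset of Hilbert space.
It follows that $(X,d^\alpha)$ embeds into Hilbert space for every $\alpha\in(0,1)$.
The distortion $c_2(X_r)$ grows very slowly with $|X_r|$, and we do not determine the fastest growth that is possible under the hypotheses of Question~\ref{q:main}.
\end{remark}

\begin{remark}
The same space embeds into every Banach space $Y$ that fails type $2-\varepsilon$ or cotype $2+\varepsilon$ for some $\varepsilon>0$.
By the Maurey--Pisier theorem~\cite{MP}, such a space contains the spaces $\ell_p^n$ uniformly for some $p\in[1,\infty]\setminus\{2\}$.
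It therefore contains the $X_r$ with bounded distortion, and the proof above applies with $Y$ in place of $L_p$.
\end{remark}

\section{Proof of Theorem~\ref{thm:finite}}
In the first two subsections, $(X,d)$ is a metric space with $n\ge2$ points and $M=M_2(X)$. Balls $B(x,\rho)$ are closed.

\subsection{The upper bound at one scale}
The use of duality together with a resolvent follows Ball's proof of his extension theorem~\cite{Ball}.
An entropy estimate will take the place of the cotype assumption in that proof.
Estimates of this kind are familiar in the study of random walks, see for example~\cite{BDKY}.

Let $w$ assign a positive weight to each unordered pair of distinct points of $X$. Write
\[
Lu(x)=\sum_{y\ne x}w(x,y)(u(x)-u(y)),
\qquad
W=\sum_{\{x,y\}}w(x,y)d(x,y)^2.
\]
\begin{lemma}\label{lem:resolvent}
Let $m:X\to(0,\infty)$, regarded as a diagonal matrix. Then $G=(m+L)^{-1}m$ is a stochastic matrix with positive entries, and
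\[
\sum_{x,y}m(x)G(x,y)d(x,y)^2\le2M^2W.
\]
\end{lemma}
\begin{proof}
For large $\tau$, the matrix $P=I-\tau^{-1}m^{-1}L$ is stochastic, has positive entries, and is reversible with respect to $m$.
It satisfies $\sum_{x,y}m(x)P(x,y)d(x,y)^2=2W/\tau$. Moreover,
\[
G=\big(I+\tau(I-P)\big)^{-1}=\sum_{t=0}^\infty\frac{\tau^t}{(1+\tau)^{t+1}}P^t.
\]
The coefficients form a probability distribution with mean $\tau$. Applying Markov type $2$ to each $P^t$ gives the estimate.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $K\ge2$ and $\rho>0$, and let $A_1,\ldots,A_k$ be a partition of $X$ into $k\le K$ nonempty sets.
There are probability vectors $(\nu_x)_{x\in X}$ on $[k]$ such that, for all $x,y\in X$,
\[
\sum_{i=1}^k\nu_x(i)d(x,A_i)^2\le\rho^2,
\qquad
\big\|\sqrt{\nu_x}-\sqrt{\nu_y}\big\|_2^2\le\frac{M^2\log K}{2\rho^2}\,d(x,y)^2.
\]
\end{lemma}
\begin{proof}
Put $\lambda=M^2(\log K)/(2\rho^2)$, and suppose that no such family exists.
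The left sides of the required inequalities are continuous convex functions on the compact convex set of all families $\nu=(\nu_x)$.
By the separation theorem, there are weights $m(x),w(x,y)\ge0$ such that every $\nu$ satisfies
\begin{equation}\label{eq:dual}
\sum_xm(x)\sum_i\nu_x(i)d(x,A_i)^2
+\sum_{\{x,y\}}w(x,y)\big\|\sqrt{\nu_x}-\sqrt{\nu_y}\big\|_2^2
>\rho^2\sum_xm(x)+\lambda W.
\end{equation}
By compactness, we may increase the weights slightly and assume that they are all positive.

Set $\kappa=4\rho^2/\log K$ and $G=(\kappa m+L)^{-1}\kappa m$.
Let $u_i=G\mathbf 1_{A_i}$, and take $\nu_x(i)=u_i(x)\in(0,1]$.
By Lemma~\ref{lem:resolvent}, the first sum in~\eqref{eq:dual} is at most
\[
\sum_{x,y}m(x)G(x,y)d(x,y)^2\le\frac{2M^2W}\kappa=\lambda W.
\]
For the second sum, we use $4(\sqrt a-\sqrt b)^2\le(a-b)(\log a-\log b)$ and $Lu_i=\kappa m(\mathbf 1_{A_i}-u_i)$. They give the bound
\[
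\begin{aligned}
\frac14\sum_i\sum_xLu_i(x)\log u_i(x)
&=\frac\kappa4\sum_xm(x)\sum_i\big(\mathbf 1_{A_i}(x)-u_i(x)\big)\log u_i(x)\\
&\le\frac\kappa4\sum_xm(x)\sum_iu_i(x)\log\frac1{u_i(x)}\\
&\le\frac{\kappa\log K}4\sum_xm(x)=\rho^2\sum_xm(x).
\end{aligned}
\]
These two estimates contradict~\eqref{eq:dual}.
\end{proof}

By coloring a net, we can replace the total number of cells by a local count.
\begin{lemma}\label{lem:local}
Let $K\ge2$, $\rho>0$, and $\varnothing\ne T\subseteq X$. Suppose that $|T\cap B(a,8\rho)|\le K$ for every $a\in T$.
Then there is a map $F$ from $X$ to the unit ball of $\ell_2(T)$ such that
\begin{enumerate}
\item $F$ has Lipschitz constant at most $4M\sqrt{\log K}/\rho$;
\item $\|F(x)\|\ge1/2$ whenever $d(x,T)\le\rho$;
\item $F(x)$ and $F(y)$ have disjoint supports whenever $d(x,y)\ge8\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
A greedy procedure gives a surjective coloring $c:T\to[k]$, with $k\le K$, in which distinct points of the same color are more than $8\rho$ apart.
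Let $\pi(x)$ be a point of $T$ nearest to $x$, and put $A_i=\{x:c(\pi(x))=i\}$.
Apply Lemma~\ref{lem:kernel} to this partition, with $\rho/2$ in place of $\rho$. For $a\in T$, define
\[
\eta_a(x)=\min\Big\{1,\Big(4-\frac{d(x,a)}\rho\Big)_+\Big\},
\qquad
F_a(x)=\eta_a(x)\sqrt{\nu_x(c(a))}.
\]
The function $\eta_a$ vanishes when $d(x,a)\ge4\rho$, which gives (3).
It also follows that, for each $x$, at most one point $a$ of each color has $\eta_a(x)\ne0$. Hence $\|F(x)\|\le1$.

To prove (1), write
\[
F_a(x)-F_a(y)=\eta_a(x)\Big(\sqrt{\nu_x(c(a))}-\sqrt{\nu_y(c(a))}\Big)
+\big(\eta_a(x)-\eta_a(y)\big)\sqrt{\nu_y(c(a))}.
\]
The first term is nonzero for at most one point of each color, and the second for at most two. Therefore
\[
\|F(x)-F(y)\|\le\big(M\sqrt{2\log K}+\sqrt2\big)\frac{d(x,y)}\rho
\le4M\sqrt{\log K}\,\frac{d(x,y)}\rho.
\]

Finally, let $d(x,T)\le\rho$. By Markov's inequality, the colors $i$ with $d(x,A_i)\le\rho$ have total $\nu_x$-mass at least $3/4$.
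For such a color, choose $z\in A_i$ with $d(x,z)\le\rho$.
Then $d(z,T)\le2\rho$, so $a=\pi(z)$ has color $i$ and satisfies $d(x,a)\le3\rho$. Thus $\eta_a(x)=1$.
This shows that $\|F(x)\|^2\ge3/4$, which gives (2).
\end{proof}

\subsection{The upper bound at all scales}
We charge each scale to the local growth of balls, so that the costs telescope.
This principle comes from measured descent~\cite{KLMN} and is also used in~\cite{CNR}.
\begin{lemma}\label{lem:glue}
We have $c_2(X)\lesssim M\sqrt{\log n}$.
\end{lemma}
\begin{proof}
For $\rho\in\{2^k:k\in\Z\}$ and $x\in X$, put
\[
\gamma_\rho(x)=\log\frac{|B(x,32\rho)|}{|B(x,\rho/2)|},
\qquad
\Gamma_\rho(x)=\log\frac{|B(x,64\rho)|}{|B(x,\rho/4)|}.
\]
By telescoping, $\sum_\rho\Gamma_\rho(x)\le8\log n$.

\textbf{Step 1. Definition of the embedding.}
For integers $j\ge-2$, let $Y_{\rho,j}=\{x:2^j\le\gamma_\rho(x)<2^{j+1}\}$.
Only finitely many of these sets are nonempty.
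In each nonempty one, choose a maximal subset $T$ whose points are more than $\rho$ apart.
Given $a\in T$, let $b$ minimize $|B(b,\rho/2)|$ over $T\cap B(a,8\rho)$.
The balls of radius $\rho/2$ centered in $T\cap B(a,8\rho)$ are disjoint and contained in $B(b,32\rho)$. Hence
\[
|T\cap B(a,8\rho)|\le\exp(\gamma_\rho(b))\le\exp(2^{j+2}).
\]
Let $F_{\rho,j}$ be given by Lemma~\ref{lem:local} with $K=\exp(2^{j+2})$, and set
\[
\Phi_{\rho,j}(x)=\big(\rho-4d(x,Y_{\rho,j})\big)_+F_{\rho,j}(x).
\]
The Lipschitz constant of $\Phi_{\rho,j}$ is at most $4+8M2^{j/2}\le16M2^{j/2}$.
For integers $0\le i\le\log_2n$, we also use the $1$-Lipschitz functions
\[
\psi_i(x)=\min\{t\ge0:|B(x,t)|\ge2^i\}.
\]
Let $\Phi$ be the orthogonal direct sum of all the $\Phi_{\rho,j}$ and $\psi_i$.

\textbf{Step 2. The Lipschitz constant.}
If $\Phi_{\rho,j}(x)\ne0$, some $z\in Y_{\rho,j}$ satisfies $d(x,z)<\rho/4$. Then $2^j\le\gamma_\rho(z)\le\Gamma_\rho(x)$. It follows that
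\[
\sum_{\rho,j:\ \Phi_{\rho,j}(x)\ne0}2^j\le2\sum_\rho\Gamma_\rho(x)\le16\log n.
\]
Using this at both $x$ and $y$, we obtain
\[
\|\Phi(x)-\Phi(y)\|^2\le\big(2^{13}M^2\log n+1+\log_2n\big)d(x,y)^2.
\]

\textbf{Step 3. Separation of points.}
Given $x\ne y$, choose $\rho$ with $8\rho\le d(x,y)<16\rho$.
If $\gamma_\rho(x)\ge1/4$, then $x\in Y_{\rho,j}$ for some $j$.
Parts (2) and (3) of Lemma~\ref{lem:local} give $\|\Phi_{\rho,j}(x)-\Phi_{\rho,j}(y)\|\ge\rho/2$.

Otherwise, put $v=|B(x,\rho/2)|$. Since $B(y,7\rho)\subseteq B(x,32\rho)\setminus B(x,\rho/2)$,
\[
|B(y,7\rho)|\le(e^{1/4}-1)v<v/2.
\]
Choose $i$ with $v/2<2^i\le v$. Then $\psi_i(x)\le\rho/2$ and $\psi_i(y)>7\rho$.
In both cases $\|\Phi(x)-\Phi(y)\|\ge d(x,y)/32$, and the lemma follows from Step~2.
\end{proof}

\subsection{Nonnegative curvature and the lower bound}
\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The first assertion is Lemma~\ref{lem:glue}.
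To apply it to a complete CBB$(0)$ space, we recall the dyadic argument behind Ohta's theorem~\cite{Ohta}.
For a stationary reversible chain $(Z_t)$ and a map $f$ into the space, put $\varphi(t)^2=\E\,d(f(Z_t),f(Z_0))^2$.
Given $Z_t$, the states $Z_0$ and $Z_{2t}$ are independent and identically distributed.
Thus~\eqref{eq:ls} gives $\varphi(2t)\le\sqrt2\,\varphi(t)$.
Since $\varphi$ is subadditive, the binary expansion of $t$ yields
\[
\varphi(t)\le\sum_{0\le j\le\log_2t}2^{j/2}\varphi(1)\le(2+\sqrt2)\sqrt t\,\varphi(1).
\]
Hence every subset has $M_2\le2+\sqrt2$, and the upper bound $O(\sqrt{\log n})$ follows.

For the matching lower bound, we combine~\cite{ANN} with the expander argument of~\cite{LLR}.
Let $(V,\sigma)$ be an $n$-vertex expander of bounded degree with its path metric, and let $\frac12\le\alpha\le1$.
Suppose that $f:V\to\ell_2$ is $1$-Lipschitz for the metric $\sigma^\alpha$.
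The spectral gap bounds the average of $\|f(x)-f(y)\|^2$ over all pairs by a constant, while at least half of the pairs satisfy $\sigma(x,y)\gtrsim\log n$. Therefore
\begin{equation}\label{eq:expander}
c_2(V,\sigma^\alpha)\gtrsim(\log n)^\alpha.
\end{equation}
Since $(V,\sqrt\sigma)$ embeds into $\mathcal P_2(\R^3)$ with distortion at most $2$, the case $\alpha=1/2$ completes the proof.
\end{proof}

\begin{remark}
The dependence on $M_2$ in Theorem~\ref{thm:finite} is optimal as well.
Let $\Delta\asymp\log n$ be the diameter of the expander above.
On its vertex set, $\sigma\le\sigma^{2\alpha}\le\Delta^{2\alpha-1}\sigma$.
The triangle inequality for $\sigma$ then gives $M_2(V,\sigma^\alpha)\le\Delta^{\alpha-1/2}$.
By~\eqref{eq:expander}, the order $M\sqrt{\log n}$ is attained for every $1\le M\le\sqrt{\log n}$.
\end{remark}

\begin{remark}
For $p\ge2$, one has $M_2(L_p)\lesssim\sqrt p$ by~\cite{NPSS}.
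Theorem~\ref{thm:finite} therefore bounds the Euclidean distortion of $n$ points in $L_p$ by $O(\sqrt{p\log n})$.
In particular, it is $o(\log n)$ whenever $p=o(\log n)$, as conjectured in~\cite{NR}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ANN} A.~Andoni, A.~Naor, and O.~Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 657--700.

\bibitem{Ball} K.~Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. \textbf{2} (1992), 137--172.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. \textbf{43} (2015), 2332--2373.

\bibitem{Bou} J.~Bourgain, \emph{On Lipschitz embedding of finite metric spaces in Hilbert space}, Israel J. Math. \textbf{52} (1985), 46--52.

\bibitem{CNR} A.~Chang, A.~Naor, and K.~Ren, \emph{Random zero sets with local growth guarantees}, arXiv:2410.21931.

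\bibitem{EMN} A.~Eskenazis, M.~Mendel, and A.~Naor, \emph{Nonpositive curvature is not coarsely universal}, Invent. Math. \textbf{217} (2019), 833--886.

\bibitem{KP} M.~I.~Kadec and A.~Pe{\l}czy\'nski, \emph{Bases, lacunary sequences and complemented subspaces in the spaces $L_p$}, Studia Math. \textbf{21} (1962), 161--176.

\bibitem{KN} S.~Khot and A.~Naor, \emph{Nonembeddability theorems via Fourier analysis}, Math. Ann. \textbf{334} (2006), 821--852.

\bibitem{KLMN} R.~Krauthgamer, J.~R.~Lee, M.~Mendel, and A.~Naor, \emph{Measured descent: a new embedding method for finite metrics}, Geom. Funct. Anal. \textbf{15} (2005), 839--858.

\bibitem{Kw} S.~Kwapie\'n, \emph{Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients}, Studia Math. \textbf{44} (1972), 583--595.

\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. \textbf{7} (1997), 535--560.

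\bibitem{LNP} J.~R.~Lee, A.~Naor, and Y.~Peres, \emph{Trees and Markov convexity}, Geom. Funct. Anal. \textbf{18} (2009), 1609--1659.

\bibitem{LLR} N.~Linial, E.~London, and Y.~Rabinovich, \emph{The geometry of graphs and some of its algorithmic applications}, Combinatorica \textbf{15} (1995), 215--245.

\bibitem{MP} B.~Maurey and G.~Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. \textbf{58} (1976), 45--90.

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Metric cotype}, Ann. of Math. (2) \textbf{168} (2008), 247--298.

\bibitem{Naor} A.~Naor, \emph{Comparison of metric spectral gaps}, Anal. Geom. Metr. Spaces \textbf{2} (2014), 1--52.

\bibitem{NPSS} A.~Naor, Y.~Peres, O.~Schramm, and S.~Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. \textbf{134} (2006), 165--197.

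\bibitem{NR} A.~Naor and K.~Ren, \emph{Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$}, Ars Inven. Anal. (2026), Paper No.~2.

\bibitem{NY} A.~Naor and R.~Young, \emph{Foliated corona decompositions}, Acta Math. \textbf{229} (2022), 55--200.

\bibitem{Ohta} S.~Ohta, \emph{Markov type of Alexandrov spaces of non-negative curvature}, Mathematika \textbf{55} (2009), 177--189.

\bibitem{SZ} L.~Sun and Y.~Zhang, \emph{The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature}, arXiv:2609.08754.
\end{thebibliography}
\end{document}
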